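\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Grothendieck's problem for products of $3$-manifold groups]{Products of $3$-manifold groups contain no finitely presented Grothendieck pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a direct product of finitely many finitely generated $3$-manifold groups. We prove that the inclusion of a finitely presented proper subgroup $P<G$ never induces an isomorphism $\widehat P\to\widehat G$. Consequently, the square of the Weeks manifold group is profinitely rigid among finitely presented groups. The main step shows that a finitely presented fibre product of two Kleinian groups, meeting both factors, has a virtually polycyclic common quotient.
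\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a group $G$ assemble into its profinite completion $\widehat G$, and a homomorphism $u:H\to G$ extends to $\widehat u:\widehat H\to\widehat G$. The following problem goes back to Grothendieck \cite{Gro}.

\begin{question}\label{question}
Suppose that $G$ and $H$ are finitely presented and residually finite. If $\widehat u$ is an isomorphism, must $u$ be one?
\end{question}

Such a $u$ is injective, so this is a question about subgroups. As in \cite{LR}, we call $(G,P)$ a \emph{Grothendieck pair} if $P$ is a proper subgroup of $G$ and $\widehat P\to\widehat G$ is an isomorphism. The group $G$ is \emph{Grothendieck rigid} if no finitely generated $P$ has this property.

The classical examples are fibre products. Platonov and Tavgen' \cite{PT} found a finitely generated one in a product of two free groups. Bridson and Grunewald \cite{BG} answered Question \ref{question} negatively with finitely presented ones in the squares of certain word-hyperbolic groups.

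\bigskip

We now turn to $3$-manifolds. After work of Long and Reid \cite{LR} and of Boileau and Friedl \cite{BF}, Sun \cite{Sun} proved that each finitely generated $3$-manifold group is Grothendieck rigid. Products of these groups need not be, and finite presentability becomes the decisive issue. There are no finitely presented Grothendieck pairs in products of free and surface groups, by Bridson and Wilton \cite{BW}, or in powers of Seifert groups with hyperbolic base, by Bridson, Reid and Spitler \cite{BRS}.

Hyperbolic factors are not covered by these results. Let $\Gamma$ be the group of the Weeks manifold, or of the $4$-fold cyclic branched cover of the figure-eight knot. Bridson and Reid \cite[Theorem A]{BR} showed that $\Gamma\times\Gamma$ contains infinitely many non-isomorphic finitely generated subgroups that give Grothendieck pairs. They also showed that every finitely generated residually finite group with completion $\widehat\Gamma\times\widehat\Gamma$ embeds in $\Gamma\times\Gamma$, inducing an isomorphism of completions. This leaves open whether such a proper subgroup can be finitely presented. We settle the problem for all products of $3$-manifold groups.

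\begin{theorem}\label{main}
Let $G=G_1\times\cdots\times G_n$, where each $G_i$ is a finitely generated $3$-manifold group. If $P<G$ is a finitely presented proper subgroup, then $\widehat P\to\widehat G$ is not an isomorphism.
\end{theorem}

Together with the theorem of Bridson and Reid, this gives the following.

\begin{corollary}
For either of the two groups $\Gamma$ above, $\Gamma\times\Gamma$ is determined by its finite quotients among finitely presented residually finite groups, but not among finitely generated ones.
\end{corollary}

The new ingredient is a structure theorem. A subgroup $P<G_1\times\cdots\times G_n$ is \emph{subdirect} if it maps onto every factor. Its image $P_{ij}$ in $G_i\times G_j$ is then the fibre product of two epimorphisms $G_i\to Q_{ij}\leftarrow G_j$.

\begin{theorem}\label{fibre}
Let $P<G_1\times\cdots\times G_n$ be finitely presented and subdirect. Suppose that $G_1$ and $G_2$ are torsion-free non-elementary Kleinian groups, and that $P$ meets each of them nontrivially. Then $Q_{12}$ is virtually polycyclic.
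\end{theorem}

It follows that finitely presented subgroups of a product of two finitely generated Kleinian groups are separable (Corollary \ref{separable}). Theorem \ref{fibre} belongs to the line of work that runs from Baumslag and Roseblade \cite{BaR} through \cite{BM,BHMS,CL}. The factors treated there split over small subgroups, whereas the group of a finite volume hyperbolic $3$-manifold has no such splitting.

Part of our proof resembles the strategy of \cite{Sun}: a subgroup in a Grothendieck pair cannot be separable, and a nonseparable subgroup of a $3$-manifold group is exposed by the large normalizers of its virtual fibre groups. Sun's theorem lets us assume that $P$ is subdirect. If one factor splits over an abelian group, then finite presentability produces a dense finitely generated subgroup of a second factor, and a normalizer argument shows that this subgroup is everything.

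For two Kleinian factors, a normalizer argument again supplies the first step: it yields orbits of a pseudo-Anosov flow whose differences generate almost the whole fibre group. From these orbits we build a horseshoe, and we isolate it by a cohomology class of a finite cover. The idea of isolating sets of orbits in this way comes from Liu \cite{Liu} and Hadari \cite{Had}. Degenerating along the class converts a bound on the second homology of $P$ into a counting inequality in $Q_{12}$. Random walks violate this inequality unless $Q_{12}$ is virtually polycyclic.

The paper is organized as follows. Section \ref{prelim} collects the facts we need and reduces to subdirect products. Section \ref{normalizers} treats factors that split over abelian groups. Section \ref{horseshoe} constructs the horseshoe, and Section \ref{homology} uses it to prove Theorem \ref{fibre}. Section \ref{final} proves Theorem \ref{main}.

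\section{Preliminaries on $3$-manifold groups and specialization}\label{prelim}

We first recall the results that we quote. We then prove two lemmas, one on projections of Grothendieck pairs and one on chain complexes.

\subsection{$3$-manifold groups}

The words \emph{dense} and \emph{separable} refer to the profinite topology. A normal subgroup is dense exactly when the quotient has no nontrivial finite quotient. A group is \emph{LERF} if its finitely generated subgroups are separable, so a LERF group has no proper dense finitely generated subgroup. Unless we say otherwise, Kleinian groups are finitely generated, torsion-free and non-elementary.

We use the following facts. Those without a reference are surveyed in \cite{AFW}; (F2) and (F4) rest on \cite{Ago,Wis}.
\begin{enumerate}
\item[(F1)] Finitely generated $3$-manifold groups are finitely presented, residually finite and good in the sense of Serre. Their abelian subgroups are finitely generated.
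\item[(F2)] Kleinian, Seifert and polycyclic groups are LERF, and so are free products of LERF groups.
\item[(F3)] A finitely generated subgroup of a geometrically finite Kleinian group is geometrically finite or a virtual fibre group.
\item[(F4)] A finite volume hyperbolic $3$-manifold is virtually fibred, and the convex cocompact subgroups of its group are virtual retracts. Every Kleinian group is isomorphic to a subgroup of a lattice \cite{Bro}.
\item[(F5)] Given a lattice and two distinct points of $\partial\mathbb H^3$, the lattice contains a closed quasi-Fuchsian surface group whose limit circle separates the two points \cite{KM,CF}.
\end{enumerate}

By geometrization, every finitely generated $3$-manifold group has a finite index subgroup that is \emph{standard}. By this we mean that it is torsion-free, is the group of a compact orientable $3$-manifold, and is of one of these types:
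\begin{enumerate}
\item[(A)] polycyclic;
\item[(B)] a nontrivial free product;
\item[(C)] the group of an oriented circle bundle over a surface of negative Euler characteristic;
\item[(D)] the group of an irreducible, $\partial$-irreducible manifold with nontrivial torus decomposition, whose Seifert pieces have hyperbolic base;
\item[(E)] Kleinian.
\end{enumerate}
Groups of types (A), (C) and (E) are LERF. Groups of types (B), (C) and (D) act minimally on nontrivial trees with abelian edge stabilizers.

\subsection{Two lemmas}

\begin{lemma}\label{subdirect}
Let $G$ be a product of standard groups $G_1,\dots,G_n$, and let $P<G$ be finitely generated. If $\widehat P\to\widehat G$ is an isomorphism, then $P$ is subdirect.
\end{lemma}

\begin{proof}
The image $H$ of $P$ in $G_1$ is dense, so we may assume that $G_1$ is not LERF. The projection $\widehat G\to\widehat G_1$ factors through a surjection $\widehat G=\widehat P\to\widehat H$. Hence $\widehat H\cong\widehat G_1\times Z$, where $Z$ is the kernel of $\widehat H\to\widehat G_1$.

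Let $d$ be the cohomological dimension of $G_1$. We claim that $\widehat G_1$ has a closed subgroup $U$ with $H^d(U;\mathbb F_p)\ne0$ for all primes $p$. If $d=3$, then $G_1$ has the group of a closed orientable aspherical manifold as a free factor, and $U=\widehat G_1$ works by goodness. Otherwise $d=2$, and some free factor has a decomposition torus by (F2). All subgroups of the torus group are separable \cite[Section 3]{Sun}, so its closure $U\cong\widehat\Z^2$ works.

If $Z\ne1$, it contains a nontrivial procyclic pro-$p$ group $Z_0$, and $H^{d+1}(U\times Z_0;\mathbb F_p)\ne0$. This is impossible, because $H$ is good and has dimension at most $d$. So $\widehat H\to\widehat G_1$ is an isomorphism, and $H=G_1$ by Sun's theorem.
\end{proof}

\begin{lemma}\label{specialize}
Let $\Bbbk$ be a field, and let $\mathcal C$ be a chain complex of free $\Bbbk[s]_{(s)}$-modules with $H_3(\mathcal C/s)=0$. Any $2$-cycles that are linearly independent in $H_2(\mathcal C/s)$ are linearly independent in $H_2(\mathcal C\otimes\Bbbk(s))$.
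\end{lemma}

\begin{proof}
By the long exact sequence, $H_2(\mathcal C)$ has no $s$-torsion. So a relation over $\Bbbk(s)$ can be rescaled to a relation in $H_2(\mathcal C)$ with some coefficient a unit. Now reduce modulo $s$.
\end{proof}

\section{Abelian splittings and normalizers of dense subgroups}\label{normalizers}

In this section we first extract a finitely generated subgroup of $G_2$ from a splitting of $G_1$. We then show that this subgroup cannot be both dense and proper.

Suppose that a group acts minimally on a nontrivial tree with abelian edge stabilizers. Then every nonabelian normal subgroup $N$ contains a hyperbolic element, and hence acts minimally. Indeed, otherwise $N$ fixes a vertex, and so the whole tree, or $N$ fixes an end. In both cases each finitely generated subgroup of $N$ fixes an edge, so $N$ is abelian.

The next lemma is a variant of an argument of Short \cite{Sho}; see also \cite{BM}.

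\begin{lemma}\label{short}
Let $P<G_1\times\cdots\times G_n$ be finitely presented and subdirect. Suppose that $G_1$ acts minimally on a nontrivial tree $T$ with abelian edge stabilizers, and that $P\cap G_1$ is nonabelian. Let $N$ be the kernel of $G_2\to Q_{12}$. Then $N$ lies in a finitely generated subgroup $\Sigma<G_2$ with $\Sigma/N$ abelian.
\end{lemma}

\begin{proof}
Choose $t\in P\cap G_1$ hyperbolic on $T$. Since $P$ is finitely presented, it acts on a tree $T'$ with finitely generated edge stabilizers and an equivariant map $T'\to T$ \cite[Theorem VI.4.4]{DD}. Some edge on the axis of $t$ in $T'$ is not collapsed by this map. Its stabilizer $P^e$ has abelian image in $G_1$.

The kernel $K$ of $P\to G_1$ commutes with $t$, so it acts on this axis by translations. If $k\in K$ translated nontrivially, then some $k^at^b$ with $b\neq0$ would be elliptic on $T'$, and hence on $T$. But it acts on $T$ as $t^b$. Thus $K<P^e$. The image of $K$ in $G_2$ is $N$, so we can take $\Sigma$ to be the image of $P^e$.
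\end{proof}

\begin{proposition}\label{normalizer}
Let $G$ be standard, and let $N\lhd G$ be dense and nonabelian. If $N$ lies in a finitely generated subgroup $\Sigma$ with $\Sigma/N$ abelian, then $N=G$.
\end{proposition}

\begin{proof}
It suffices to show that $\Sigma=G$, and this is clear if $G$ is LERF. In types (B) and (D), $\Sigma$ acts minimally, hence cocompactly, on the Bass--Serre tree $T$. In type (B) the edge groups are trivial, so $\Sigma$ has finite index and equals $G$.

Assume type (D). For a vertex group $G^v$, the group $\Sigma^v=\Sigma\cap G^v$ is finitely generated and has finitely many orbits of edges at $v$. We claim that $\Sigma^v$ has finite index in $G^v$ or is a virtual fibre group. The latter means that a finite index subgroup of $G^v$ maps onto $\Z$, with kernel of finite index in $\Sigma^v$.

Suppose that $G^v$ is Kleinian, realized geometrically finitely, and that the claim fails. By (F3), $\Sigma^v$ is geometrically finite of infinite index, so its limit set is smaller than that of $G^v$. The parabolic points of the edges at $v$ then accumulate in the domain of discontinuity of $\Sigma^v$. So they form infinitely many orbits, a contradiction. For a Seifert piece, the same argument shows that $\Sigma^v$ has finite index image in the base group. The two alternatives occur according to whether $\Sigma^v$ meets the fibre subgroup.

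The edge groups at $v$ meet $\Sigma$ in rank $2$ in the first alternative and in rank $1$ in the second. So this rank is constant on $T$. If it is $2$, then cocompactness gives $[G:\Sigma]<\infty$. The same reasoning proves:
\begin{enumerate}
\item[($\dagger$)] a finitely generated subgroup that contains $N$ and meets an edge group in rank $2$ is equal to $G$.
\end{enumerate}

Suppose that the rank is $1$, and let $x$ be the base point of $G/\Sigma$. Call an element $z$ of an edge group \emph{transverse} if $\langle z\rangle x$ is infinite. For any two transverse elements $z,z'$, there are nonzero integers $a,b$ with $z'^{ak}x=z^{bk}x$ for all $k\in\Z$. If both lie in one $G^v$, take powers with the same image in $\Z$. In general, apply this along a path in $T$.

Fix a transverse $z$. For $h\in\Sigma$, the element $hzh^{-1}$ is transverse, so there are nonzero $a,b$ with
\begin{equation}\label{dilation}
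hz^{ak}x=z^{bk}x\qquad(k\in\Z).
\end{equation}
The ratio $\lambda(h)=b/a$ defines a homomorphism $\Sigma\to\Q^\times$, a version of the spirality character used in \cite{Sun}. Its kernel $\Sigma_0$ contains $N$, and $\Sigma_0/N$ is finitely generated. So for some $c\ne0$, the group $\Sigma_0$ is exactly the pointwise stabilizer of $\langle z^c\rangle x$. Therefore the normalizer of $\Sigma_0$ contains $z^c$ as well as $\Sigma$. By ($\dagger$), $G=\langle\Sigma,z^c\rangle$, and $\Sigma_0$ is normal in $G$.

By \eqref{dilation}, the element $z^{-b}hz^ah^{-1}$ fixes $\langle z^b\rangle x$ pointwise, so it lies in $\Sigma_0$. Hence the infinite cyclic group $\langle z\rangle$ is commensurated in $G/\Sigma_0$, and $\lambda$ extends to a homomorphism $G/\Sigma_0\to\Q^\times$. This homomorphism is trivial, since $N$ is dense. So $\Sigma=\Sigma_0$ and $G/\Sigma\cong\Z$, which contradicts density.
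\end{proof}

\section{The construction of a horseshoe in a finite cover}\label{horseshoe}

In this section we first choose orbits of a suspension flow that have large image in a given quotient. We then isolate them by a cohomology class. The outcome is Proposition \ref{model}, the only result of the section that is used later.

\subsection{The transition graph}

In this subsection and the next, $G$ is a fibred lattice. Let $\phi:G\to\Z$ be the fibration, with orientable fibre, and let $S=\ker\phi$.

The monodromy has an invariant train track suited to its expanding lamination \cite{PP,Ago2}. Add the complementary discs to obtain a complex $K$ with $\pi_1K=S$. The monodromy is represented by a cellular map $f:K\to K$ that sends edges to train paths. Let $A_*=\Z G\otimes_{\Z S}C_*(\widetilde K)$, with the cells of $K$ as a basis. Then $f$ induces a chain map $F:A_*\to A_*$, and the mapping cone of $1-F$ is a free resolution of $\Z$ over $\Z G$.

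Each $F\sigma$ is a sum of terms $\pm g\sigma'$ with $\phi(g)=1$. For each such term, draw an arrow from $\sigma$ to $\sigma'$ labelled $g$. This gives the \emph{transition graph} $\Phi$. The label of a directed path is the product of the labels of its arrows.

Passing to a power of $f$ replaces $F$ by a power and $G$ by a finite index subgroup. The transition matrix has spectral radius greater than $1$, so after doing this we may fix an edge $e$ with at least two loops in $\Phi$. Let $\Pi_k$ be the set of labels of closed directed paths of length $k$ at $e$. The following properties hold.
\begin{enumerate}
\item[(T1)] Distinct directed paths with the same endpoints have distinct labels, because train paths in $\widetilde K$ are embedded.
\item[(T2)] Each $0$-cell and each $2$-cell has exactly one outgoing arrow, because $f$ is cellular and the monodromy permutes the complementary regions.
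\item[(T3)] The occurrences of $e$ along $f^k(e)$ have gaps bounded independently of $k$, because $f^k(e)$ follows a leaf of a minimal lamination.
\end{enumerate}

\begin{lemma}\label{differences}
For large $k$, the group $S_k=\langle g^{-1}g':g,g'\in\Pi_k\rangle$ has finite index in $S$.
\end{lemma}

\begin{proof}
Fix $t\in\Pi_1$. Both $t\Pi_k$ and $\Pi_kt$ lie in $\Pi_{k+1}$, so both $S_k$ and $t^{-1}S_kt$ lie in $S_{k+1}$. By (T3), each $S_k$ is generated by a subset of one fixed finite set. So the sequence stabilizes at a finitely generated group $S_\infty$ with $t^{-1}S_\infty t<S_\infty$. Equality holds because $S_\infty$ is separable.

The group $\langle S_\infty,t\rangle$ contains $\Pi_1$, so it is nonabelian by (T1). Hence $S_\infty$ is non-elementary. It has infinite index in its normalizer, so it is not geometrically finite. By (F3) it is a virtual fibre group. Thus $\langle S_\infty,t\rangle$ has finite index in $G$, and $S_\infty$ has finite index in $S$.
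\end{proof}

We say that a finitely supported probability measure $\mu$ on a group has \emph{fast decay} if $\sup_y\mu^{*j}(y)\le c(1+j)^{-3}$ for some $c$ and all $j\geq0$. The next lemma is the standard Nash inequality argument; compare \cite{CS}.

\begin{lemma}\label{nash}
If the elements $a^{-1}b$, with $a,b$ in the support of $\mu$, generate a group that is not virtually nilpotent, then $\mu$ has fast decay.
\end{lemma}

\begin{proof}
By Gromov's theorem, in the form given in \cite{DW}, the ball of radius $r$ in that group has at least $cr^{12}$ elements. For a finitely supported probability measure $\eta$ on the ambient group, put
\[
\mathcal E=\|\eta\|_2^2-\|\mu*\eta\|_2^2=\tfrac12\sum_{a,b}\mu(a)\mu(b)\|\eta-a^{-1}b\eta\|_2^2 .
\]
Comparing $\eta$ with the average of its translates by the ball gives $\|\eta\|_2\le C(r\sqrt{\mathcal E}+r^{-6})$. Taking $r$ to be a large multiple of $\|\eta\|_2^{-1/6}$ gives $\mathcal E\ge c'\|\eta\|_2^{7/3}$. So $u_j=\|\mu^{*j}\|_2^2$ satisfies $u_j-u_{j+1}\ge c'u_j^{7/6}$, and $u_j=O(j^{-6})$.
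\end{proof}

\begin{lemma}\label{generators}
Let $\pi:G\to Q$ be a homomorphism whose image is not virtually polycyclic. There are $m\ge2$, distinct loxodromic elements $\gamma_0,\dots,\gamma_m$ of some $\Pi_{k'}$, and elements $x_1,\dots,x_m$ of some $\Pi_k$, with the following property. For every $M\geq1$, put
\begin{equation}\label{letters}
\ell_p=\gamma_0^M\gamma_p^Mx_p\gamma_p^M\gamma_0^M\qquad(1\le p\le m).
\end{equation}
Then the law of $\pi(\ell_p)$, for $p$ chosen uniformly, has fast decay.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_m$ be the elements of $\Pi_k$, with $k$ as in Lemma \ref{differences}. Choose two distinct elements of some $\Pi_j$, with the same image in $Q$ if this is possible. By (T1) they generate a free monoid, so some word $a$ in them is loxodromic. Let $b$ be another word of the same length. For large $q\geq m$ the element $a^qb$ is loxodromic. Put $\gamma_p=a^pba^{q-p}$. These elements are distinct by (T1).

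If $\pi$ is injective on every $\Pi_j$, then the $m^j$ words of length $j$ in the $\ell_p$ have distinct images, and we are done. Otherwise all the $\gamma_p$ have the same image. Then the elements $\pi(\ell_p^{-1}\ell_{p'})$ generate a conjugate of $\pi(S_k)$. This group is not virtually nilpotent, since it has finite index in $\pi(S)$ and $\pi(G)/\pi(S)$ is cyclic. Now apply Lemma \ref{nash}.
\end{proof}

\subsection{Isolating the horseshoe}

Let $\mathcal S$ be the finite set of labels of arrows of $\Phi$. An \emph{ascending path} is a sequence $(y_k)$ in $G$ with $y_k^{-1}y_{k+1}\in\mathcal S$. An element of $G$ is \emph{ascending} if it is conjugate to a nonempty product of elements of $\mathcal S$. Fix a point $o\in\mathbb H^3$.

Floyd's inequality \cite{Flo} bounds the word length of $g$, and hence $|\phi(g)|$, by $Ce^{d(o,go)/2}$. So for $z\in G$, the angle that a step of an ascending path subtends at $zo$ satisfies
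\begin{equation}\label{angle}
\angle_{zo}(y_ko,y_{k+1}o)\le C'e^{-d(zo,y_ko)}\le \frac{C''}{1+(\phi(y_k)-\phi(z))^2}.
\end{equation}

\begin{lemma}\label{monotone}
There are $\kappa>0$ and a function $c(r)$ with the following property. Let $\beta$ be the oriented axis of an ascending loxodromic element, and let $z_1,z_2\in G$. Suppose that $z_1o$ and $z_2o$ lie within $r$ of $\beta$, and that the projection of $z_2o$ is ahead of that of $z_1o$ by $d\ge0$. Then $\phi(z_2)-\phi(z_1)\ge\kappa d-c(r)$.
\end{lemma}

\begin{proof}
The endpoints of $\beta$ are joined by an ascending path. By \eqref{angle}, an ascending path that avoids the $\Delta$-ball about $zo$ subtends a total angle at $zo$ that tends to $0$ uniformly as $\Delta\to\infty$. So our path has a point $y_ko$ at distance from $z_1o$ bounded in terms of $r$. The ray from $y_ko$ to the forward endpoint of $\beta$ passes boundedly close to $z_2o$. By the same argument, so does some $y_{k'}o$ with $k'\ge k$. Since the steps have bounded length and $\phi(y_{k'})-\phi(y_k)=k'-k$, the lemma follows.
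\end{proof}

Let the $\ell_p$ be as in \eqref{letters}, and put $D=\phi(\ell_p)$. A \emph{positive word} is a nonempty product of the $\ell_p$, without inverses.

\begin{proposition}\label{isolate}
For large $M$, the $\ell_p$ freely generate a subgroup $L$. Moreover, there are a finite index subgroup $G'<\phi^{-1}(D\Z)$ that retracts onto $L$, and a homomorphism $\psi:G'\to\Z$ that vanishes on $L$, such that the following hold.
\begin{enumerate}
\item If $g\in G'$ is ascending, then $\psi(g)\ge0$. If $\psi(g)=0$, then $g$ is conjugate in $G'$ to a positive word.
\item If $g\in G'$ is a product of elements of $\mathcal S$ and $\psi(g)=0$, then $\ell_1g\ell_1$ is a positive word.
\item No positive word is conjugate in $G$ to the label of a cycle of $0$-cells or of $2$-cells in $\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step I. A free product.} Write $\gamma_p^\pm$ for the fixed points of $\gamma_p$. These $2m+2$ points are distinct, since the $\gamma_p$ are distinct and have the same positive value of $\phi$. Also $x_p\gamma_p^+\ne\gamma_p^-$, since $G$ is discrete and torsion-free.

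By (F5), choose a closed quasi-Fuchsian group $H<G$ whose limit circle separates $\gamma_0^-$ from $\gamma_0^+$. We may assume that $H$ preserves both sides. Let $W$ be the convex hull of this circle, and call the side facing $\gamma_0^+$ positive. Take $o\in W$. Let $H_1<H$ be a finite index subgroup whose nontrivial elements move $o$ very far. We will choose $H_1$ after $M$.

Consider a product
\begin{equation}\label{normalform}
j=h_0w_1h_1\cdots w_kh_k\qquad(k\ge1),
\end{equation}
where the $w_i$ are nontrivial reduced words in the $\ell_p$, the $h_i$ lie in $H_1$, and $h_i\ne1$ for $0<i<k$. After cancelling powers of $\gamma_0$, the part between $h_0$ and $h_k$ is a product of \emph{syllables}
\[
\gamma_0^{\pm M},\quad\gamma_0^{\pm2M},\quad\gamma_p^{\pm M},\quad(\gamma_p^Mx_p)^{\pm1},\quad h_i .
\]
The corresponding prefixes of $j$, applied to $o$, are the corners of a broken geodesic with long segments. Extend it at its two ends by arbitrary segments in $W$ and $jW$. By the choices above, the Gromov products at the corners are bounded independently of $M$ and $H_1$.

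The local-to-global principle gives a constant $r$, independent of $M$ and $H_1$, with this property: for $M$ large and $H_1$ deep, every geodesic from $W$ to $jW$ is long and passes within $r$ of the corners, in order. Hence $W\cap jW=\emptyset$, the group $J=\langle H_1,L\rangle$ is $H_1*L$, and $L$ is free on the $\ell_p$ and convex cocompact. Lemma \ref{monotone} now gives:
\begin{enumerate}
\item[($*$)] if the axis of an ascending element meets $W$ and then $jW$, then $\phi$ is positive on every syllable. In particular, the $w_i$ are positive words and $\phi(h_i)>0$ for $0<i<k$.
\end{enumerate}

The axis of a positive word follows translates of the axes of $\gamma_0$ and of some $\gamma_p$, which are distinct lines, for distances that grow with $M$. By (T2), the labels in (3) are conjugate to powers of finitely many elements. By discreteness, the axis of a conjugate of one of these elements can follow such a line for a long distance only if it equals that line. This proves (3) for large $M$.

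A product of elements of $\mathcal S$ of the form $\ell_p$ or $\ell_1g\ell_1$ preserves an ascending path through $\gamma_0^{-M}$, $1$ and $\gamma_0^M$. By \eqref{angle}, the ends of this path are uniformly close to $\gamma_0^\mp$ when $M$ is large. So:
\begin{enumerate}
\item[($**$)] the axis of such an element crosses $W$ from the negative to the positive side. It is within $r$ of $W$ only inside a fixed ball about $o$.
\end{enumerate}

{\bf Step II. The cover and the class.} Fix $M$. By (F4), a finite index subgroup $G_0<\phi^{-1}(D\Z)$ retracts onto $L$. Choose $H_1$ inside $G_0$. Choose $r_1\ge r$ such that $W$ lies in the $r_1$-neighbourhood of $H_1o$, and then $R>2r_1$ with $\kappa(R-2r_1)-c(r_1)>D$.

The elements $g$ with $d(W,gW)\le R$ form finitely many double cosets of $H_1$. Since $J$ is separable, there is a finite index subgroup $G'<G_0$ containing $J$ such that
\begin{equation}\label{near}
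g\in G',\quad d(W,gW)\le R\qquad\Longrightarrow\qquad g\in J .
\end{equation}
Call the $G'$-translates of $W$ \emph{walls}. By \eqref{near} and Step I, distinct walls are disjoint and the stabilizer of $W$ in $G'$ is $H_1$.

Let $b_{W'}$ be the indicator function of the positive side of a wall $W'$. Put
\[
\nu(g)=\sum_{W'}\bigl(b_{W'}(gx)-b_{W'}(x)\bigr),\qquad \psi=\phi/D-\nu .
\]
The sum is finite and independent of $x\in\mathbb H^3$, so $\nu$ and $\psi$ are homomorphisms $G'\to\Z$.

{\bf Step III. The inequality.} Let $g\in G'$ be ascending. If $g$ is parabolic, then it preserves a horoball that misses all walls, so $\nu(g)=0$ and $\psi(g)>0$. The same conclusion holds if $g$ is loxodromic and its axis $\beta$ lies in a wall or meets no wall.

In the remaining case, $\beta$ meets walls $W_i$, $i\in\Z$, in this order. We have $gW_i=W_{i+q}$ for some $q\ge1$, and $\nu(g)\le q$. We choose, $g$-equivariantly, elements $y_i^\pm\in G'$ with $y_i^\pm W=W_i$ and with $y_i^\pm o$ within $r_1$ of $\beta$.

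Call $i$ \emph{near} if $d(W_i,W_{i+1})\le R$. In that case $W_i=yW$ and $W_{i+1}=yjW$, with $y\in G'$ and $j$ as in \eqref{normalform}. Put
\[
y_i^+=yh_0,\qquad y_{i+1}^-=yh_0w_1h_1\cdots w_k .
\]
If this defines only one of $y_i^-$ and $y_i^+$, let the other be equal to it. If it defines neither, choose them equal.

If $i$ is not near, then $\phi(y_{i+1}^-)-\phi(y_i^+)>D$ by Lemma \ref{monotone}. If $i$ is near, then this difference is at least $D$ by ($*$), with equality only if $(y_i^+)^{-1}y_{i+1}^-$ is a single letter $\ell_p$. If $y_i^-\ne y_i^+$, then both $i-1$ and $i$ are near, and ($*$) applied to $W_{i-1}$ and $W_{i+1}$ gives $\phi(y_i^+)>\phi(y_i^-)$. Summing over a period gives
\[
\phi(g)\ge Dq\ge D\nu(g).
\]
If equality holds, then $y_i^-=y_i^+$ for all $i$, and consecutive ones differ by letters. So $(y_0^+)^{-1}gy_0^+$ is a positive word. This proves (1).

For $g=\ell_p$, statement ($**$) and the inequality give $q=\nu(\ell_p)=1$. So $\psi$ vanishes on $L$. Finally, in the situation of (2), apply the equality case to $\ell_1g\ell_1$. By ($**$) we may take $W_0=W$. Then $y_0^+$ lies in $H_1$ and moves $o$ a distance bounded independently of $H_1$. So $y_0^+=1$, which proves (2).
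\end{proof}

\subsection{The degenerating resolution}

Let $C$ be a free resolution of $\Z$ over $\Z G'$ with a finite basis. Let $\psi:G'\to\Z$ be a homomorphism, and let $w$ be an integer function on the basis. Give a term $\pm g\tau'$ of $\partial\tau$ the \emph{weight} $\psi(g)+w(\tau')-w(\tau)$.

If all weights are nonnegative, we multiply each term by $s^{\text{weight}}$. This gives a complex $C(s)$ of free $\Z[s]G'$-modules, with differential $\partial_s$, which we call a \emph{degeneration}. After inverting $s$, the map
\begin{equation}\label{rescale}
g\tau\longmapsto s^{\psi(g)+w(\tau)}g\tau
\end{equation}
is a chain isomorphism from $C\otimes\Z[s^{\pm1}]$ to $C(s)$. So, for a right module $U$ and over the field of rational functions in $s$, the complex $U\otimes C(s)$ computes homology with coefficients in $U$ twisted by $s^\psi$. This holds for $G'$ and for all its subgroups.

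\begin{proposition}\label{model}
Let $G$ be a Kleinian group and let $1\ne N\lhd G$. Let $\pi:G\to Q$ be an epimorphism, where $Q$ is not virtually polycyclic. Then there are a finite index subgroup $G'$, a degeneration $C(s)$ over $G'$, homomorphisms $\theta,\chi:G'\to\Z$, and an element $\xi\in N\cap G'$ with $\theta(\xi)=0\ne\chi(\xi)$, such that the following holds.

The complex $C(0)$ is the direct sum of a contractible complex and a complex $B$ spanned by basis elements. The module $B_1$ has a distinguished basis element $e$, and $B$ is of one of two kinds.
\begin{enumerate}
\item[(I)] $B$ is concentrated in degree $1$, and $\theta=0$.
\item[(II)] $B$ is a complex $1-F_0:B_1\to B_1$ in degrees $2$ and $1$, where:
\begin{enumerate}
\item[(a)] there is an integer function $\delta$ on the basis with $\theta(g)+\delta(\sigma')-\delta(\sigma)=1$ for each term $\pm g\sigma'$ of $F_0\sigma$;
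\item[(b)] $F_0e=\sum_{p=1}^m\pm\ell_pe$, and $F_0$ preserves the span of the other basis elements;
\item[(c)] the $\ell_p$ freely generate a retract $L$ of $G'$, and $\theta$ is the retraction followed by the exponent sum;
\item[(d)] the law of $\pi(\ell_p)$ has fast decay.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
By (F4), we may regard $G$ as a subgroup of a lattice. The group $N$ contains a Schottky group of rank $2$, which is a virtual retract. So after passing to a finite index subgroup, the image of $N$ in $H_1(G;\Q)$ has rank at least $2$. This persists in further finite index subgroups. Hence $\xi$ and $\chi$ exist, whatever $G'$ and $\theta$ turn out to be.

Suppose first that $G$ has infinite covolume, so that its Euler characteristic is negative. By virtual fibring of the lattice, a finite index subgroup $G'$ has an epimorphism $\psi$ to $\Z$ with free kernel, possibly of infinite rank. By Feighn and Handel \cite{FH}, $G'$ is an HNN extension of a finitely generated free subgroup of $\ker\psi$, in which one associated subgroup is a free factor. This factor is proper, because the Euler characteristic is negative.

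So $G'$ is the group of an aspherical complex obtained from a rose $K$ by attaching $K'\times[0,1]$, where $K'$ is a proper subrose. One end is attached by the inclusion. The other end contributes terms with $\psi=1$. Give both $\sigma$ and $\sigma\times[0,1]$ the value $w=-\dim\sigma$. Modulo $s$, the only nonzero differentials are $\sigma\times[0,1]\mapsto\pm\sigma$. The petals outside $K'$ span a complex of kind (I).

Suppose now that $G$ is a lattice. We may assume that it is fibred, and we apply Lemma \ref{generators} and Proposition \ref{isolate}. Let $C$ be the cone of $1-F^D$, restricted to $G'$, with $e$ among the basis elements. Form the transition graph of $F^D$ for this basis. The label of each cycle is ascending, and its value under $\phi$ is $D$ times the length of the cycle. So $\psi\ge0$ on all cycles. Call an arrow \emph{tight} if it lies on a cycle with $\psi=0$.

There is a function $w$ on the vertices of this graph that gives weight $0$ to the tight arrows and positive weight to all others. To find it, subtract a small rational $\varepsilon>0$ from $\psi$ on each non-tight arrow and use a shortest path potential. After multiplying $\psi$ by an integer, we may take $w$ integral. Use the same value of $w$ on both copies of a cell in the cone. Finally, subtract a large multiple of $\dim\sigma$ from $w(\sigma)$, so that all terms coming from the boundary map of $K$ have positive weight.

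Let $F_0$ consist of the tight terms of $F^D$. Then $C(0)$ is the direct sum, over the dimensions $0,1,2$, of the cones of $1-F_0$. By Proposition \ref{isolate}(1) and (3), $F_0=0$ in dimensions $0$ and $2$, so these two cones are contractible. Let $B$ be the remaining one.

Define $\theta$ as in (c). By Proposition \ref{isolate}(1), $\theta$ equals the length on every cycle of tight arrows. Each component of the tight subgraph is strongly connected, so $\delta$ exists. By Proposition \ref{isolate}(2) and (T1), a tight cycle through $e$ is a concatenation of the loops labelled $\ell_p$. This gives (b), and (d) is Lemma \ref{generators}.
\end{proof}

\section{The second homology of a fibre product}\label{homology}

In this section we first lift the generator $e$ to cycles with controlled support. We then estimate, from above and from below, the span of the products of these cycles in the homology of $P$.

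\subsection{Cycles}

Keep the notation of Proposition \ref{model}, and put $N'=N\cap G'$. Let $\Bbbk=\Q(u)$ and $\cO=\Bbbk[s]_{(s)}$. We define a right $G'$-module $V=\bigoplus_{j\in\Z}\Bbbk v_j$.

In kind (II), the module depends on a sequence $\omega\in\{1,\dots,m\}^\Z$. Let $L$ act by
\[
v_j\ell_p=\begin{cases}v_{j+1}&\text{if }p=\omega_j,\\ u\,v_{j+1}&\text{otherwise.}\end{cases}
\]
Let $G'$ act through the retraction, and then twist by the character $2^\chi$. In kind (I), let $G'$ act by $2^\chi$ alone. In both kinds, $v_jg$ is $2^{\chi(g)}v_{j+\theta(g)}$ times a power of $u$.

\begin{lemma}\label{cycles}
For each $g\in G'$, there is a finite set $\Xi$ of translates of basis elements of $C_1$ with the following property. For every $\omega$ and $j$, there is an $\cO$-combination $c$ of $\Xi$ such that $c\equiv ge\pmod s$ and $v_j\otimes c$ is a cycle of $V\otimes_{N'}C(s)$ over $\cO$.
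\end{lemma}

\begin{proof}
Let $y$ be a basis element of $C_0$. By \eqref{rescale}, there is a chain $c_y$ over $\Z[s^{\pm1}]$ with $\partial_sc_y=s^{\psi(\xi)}\xi y-y$. Choose $b$ such that every $s^bc_y$ is defined over $\Z[s]$. For $h\in G'$, the element $h\xi h^{-1}$ lies in $N'$. It multiplies $v_j$ by a scalar $\lambda=2^{\chi(\xi)}u^a\ne1$. Hence
\[
\partial_s(v_j\otimes hc_y)=(s^{\psi(\xi)}\lambda-1)\,v_j\otimes hy ,
\]
and $(s^{\psi(\xi)}\lambda-1)^{-1}$ lies in $\cO$. So $s^bv_j\otimes hy$ is the boundary of an $\cO$-multiple of $v_j\otimes s^bhc_y$.

Since $e$ is a cycle of $C(0)$, we have $\partial_s(ge)=sa$ for a $0$-chain $a$ over $\Z[s]$. Since $H_0(C(0))=0$, we can write $a=\partial_sc'+s^ba'$ over $\Z[s]$. Now subtract from $ge$ the chain $sc'$, and also $s$ times the chains above that bound the terms of $s^ba'$. Only the coefficients of the result depend on $\omega$ and $j$.
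\end{proof}

\subsection{The counting inequality}

\begin{proof}[Proof of Theorem \ref{fibre}]
Write $Q=Q_{12}$, and write $\pi$ for both of the maps $G_1\to Q$ and $G_2\to Q$. Suppose that $Q$ is not virtually polycyclic. For $i=1,2$, apply Proposition \ref{model} to $G_i$ and $N_i=P\cap G_i$. We mark the resulting objects with the index $i$.

Let $P'<P$ be the preimage of $G_1'\times G_2'$, and let $P_{12}'$ be its image in that product. The group $P'$ is finitely presented and contains $N_1'\times N_2'$. Fix a free resolution $E_*$ of $\Z$ over $\Z P'$ in which $E_2$ has finite rank $r_0$.

Choose sequences $\omega,\omega'$ for the two factors, with modules $V,V'$ and bases $v_i,v_j'$. Let $U$ be $V\otimes_\Bbbk V'\otimes_\Bbbk\Bbbk(s)$, twisted by $s^{\psi_1+\psi_2}$. If the first factor is of kind (II), put $a_i=\pi(\ell_{\omega_0}\cdots\ell_{\omega_{i-1}})$. If it is of kind (I), let $(a_i)$ be any sequence in $Q$. Define $(b_j)$ in the same way for the second factor. We claim that, for each finite set $Y\subset\pi(G_2')$, there is a constant $c_Y$ such that
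\begin{equation}\label{count}
\#\{a_iyb_j^{-1}:0\le i,j<d,\ y\in Y\}\le r_0(d+c_Y)^2
\end{equation}
for all $d$ and all choices of the sequences.

For $y\in Y$, choose a preimage $g_y\in G_2'$. Lemma \ref{cycles} gives cycles $v_i\otimes c$ and $v'_{j-\theta_2(g_y)}\otimes c'$, with $c\equiv e_1$ and $c'\equiv g_ye_2$ modulo $s$. Their product $\zeta(i,y,j)$ represents a class in $H_2(N_1'\times N_2';U)$. We compare the spans of these classes, for $0\le i,j<d$ and $y\in Y$, in two homology groups.

{\bf Step I. The upper bound.} Fix a chain map $C^1\otimes C^2\to E_*$ over $N_1'\times N_2'$ that lifts the identity of $\Z$. Our cycles involve only a finite set of cells of $C^1\otimes C^2$, which depends only on $Y$. The images of these cells involve only finitely many elements of $P'$, and each of those elements shifts the indices of $v_i\otimes v_j'$ by a fixed amount.

So the images of all the $\zeta(i,y,j)$ lie in a subspace of $U\otimes_{P'}E_2$ of dimension at most $r_0(d+c_Y)^2$. This bounds the dimension of their span in $H_2(P';U)$, and hence in $H_2(P_{12}';U)$.

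{\bf Step II. The lower bound.} Identify the coset space $X=P_{12}'\backslash(G_1'\times G_2')$ with a subset of $Q$, by $(g_1,g_2)\mapsto\pi(g_1)^{-1}\pi(g_2)$. The action is $x\cdot(g_1,g_2)=\pi(g_1)^{-1}x\pi(g_2)$. Consider the following complex of free $\cO$-modules:
\[
\mathcal C=(V\otimes\Bbbk[X]\otimes V')\otimes_{G_1'\times G_2'}\bigl(C^1(s)\otimes_{\Z[s]}C^2(s)\bigr)\otimes_{\Bbbk[s]}\cO .
\]
Over $\Bbbk(s)$, it computes $H_*(P_{12}';U)$. Modulo $s$, the cycle $\zeta(i,y,j)$ is a nonzero multiple of $(v_i\otimes y\otimes v_j')\otimes e_1\otimes e_2$.

Assume first that both factors are of kind (II). Up to a contractible summand, $\mathcal C/s$ is then the Koszul complex, in degrees $4,3,2$, of the commuting operators $1-F_0^1$ and $1-F_0^2$. Give $(v_i\otimes x\otimes v_j')\otimes\sigma_1\otimes\sigma_2$ the bidegree $(i+\delta_1(\sigma_1),\,j+\delta_2(\sigma_2))$. By (a), the operators $F_0^1$ and $F_0^2$ have bidegrees $(1,0)$ and $(0,1)$. So $1-F_0^1$ is injective, and $1-F_0^2$ is injective on its cokernel. Hence $H_3(\mathcal C/s)=0$.

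By Lemma \ref{specialize}, it suffices to bound the span from below in $H_2(\mathcal C/s)$. By (b), we may work in the summand given by $e_1\otimes e_2$. This summand is the Koszul complex on $V\otimes\Bbbk[X]\otimes V'$ of the two operators $1-\sum\pm\ell_p$, one for each factor. It is defined over $\Q[u]_{(u)}$.

Modulo $u$, only one term of each sum survives. Up to nonzero scalars, the two sums become the maps
\[
(i,x,j)\mapsto(i+1,\pi(\ell_{\omega_i})^{-1}x,j),\qquad (i,x,j)\mapsto(i,x\pi(\ell_{\omega'_j}),j+1).
\]
Again $H_3=0$, by the bigrading. The group $H_2$ has a basis indexed by the orbits of these two commuting bijections. For $i,j\geq0$, the orbit of $(i,x,j)$ contains exactly one triple of the form $(0,x',0)$, and $x'=a_ixb_j^{-1}$. A second application of Lemma \ref{specialize} shows that the span has dimension at least the left side of \eqref{count}.

If a factor is of kind (I), then its operator is absent and the same argument applies. Its index is now constant on orbits, so the number of orbits is at least the left side of \eqref{count} for any choice of its sequence. This proves \eqref{count}.

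{\bf Step III. Random walks.} Let $(a_i)$ and $(b_j)$ be independent random walks with fast decay. For a factor of kind (II), we choose the sequence uniformly at random and use (d). For a factor of kind (I), we use the uniform measure on a finite generating set of $Q$ containing $1$, and Lemma \ref{nash}.

For $y,y'\in Q$, the probability that $a_iyb_j^{-1}=a_{i'}y'b_{j'}^{-1}$ depends only on $y$, $y'$ and $(p,q)=(i-i',j-j')$. By conditioning on the shorter of the two increments, it is at most $c\,(1+\max(|p|,|q|))^{-3}$. Let $\Lambda<\infty$ be the sum of these bounds over $\Z^2$, and let $\Lambda(y,y')\le\Lambda$ be the sum of the probabilities.

For fixed $y$, each term of $\Lambda(y,y')$ vanishes for all but finitely many $y'$. So $\Lambda(y,y')\to0$ as $y'$ leaves finite sets. Since $\pi(G_2')$ is infinite, we can choose $Y$ in it with $|Y|>r_0(\Lambda+1)$ and with $\Lambda(y,y')\le1/|Y|$ for all distinct $y,y'\in Y$.

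The expected number of ordered pairs of triples $(i,y,j)$ with the same value of $a_iyb_j^{-1}$ is then at most $d^2|Y|(\Lambda+1)$. Choose walks for which the number is no larger. By the Cauchy--Schwarz inequality, the left side of \eqref{count} is at least $d^2|Y|/(\Lambda+1)$. This contradicts \eqref{count} for large $d$.
\end{proof}

\begin{corollary}\label{separable}
Let $G_1$ and $G_2$ be finitely generated discrete subgroups of $\mathrm{PSL}_2(\mathbb C)$. Every finitely presented subgroup $P<G_1\times G_2$ is separable.
\end{corollary}

\begin{proof}
After passing to finite index subgroups, we may assume that the $G_i$ are torsion-free. Let $H_1$ and $H_2$ be the projections of $P$, and let $Q$ be their common quotient. If $P$ meets a factor trivially, then $Q$ is isomorphic to some $H_i$. If some $H_i$ is elementary, then $Q$ is abelian. Otherwise Theorem \ref{fibre} applies. In every case $Q$ is residually finite, so $P$ is separable in $H_1\times H_2$. Since the $G_i$ are LERF, finite index subgroups of $H_1\times H_2$ are separable in $G_1\times G_2$, and hence so is $P$.
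\end{proof}

\section{Proof of the main theorem}\label{final}

We first treat subdirect products of standard groups, where density alone is enough.

\begin{proposition}\label{dense}
Let $G$ be a product of standard groups $G_1,\dots,G_n$. If $P<G$ is finitely presented, subdirect and dense, then $P=G$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Put $N_i=P\cap G_i$. Note that a fibre product can be dense only if the common quotient has no nontrivial finite quotient.

{\bf Step I.} Suppose that some $N_i$, say $N_1$, is abelian. It is finitely generated by (F1), so the projection $P/N_1$ to $G_2\times\cdots\times G_n$ is finitely presented. By induction, this projection is the whole product. Thus $P$ is a fibre product of $G_1$ and $G_2\times\cdots\times G_n$ over $G_1/N_1$, and $N_1$ is dense in $G_1$. Since $G_1$ is residually finite, it is abelian. So $N_1=G_1$ and $P=G$.

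{\bf Step II.} Suppose that all the $N_i$ are nonabelian. We show that $Q_{ij}=1$ for all $i\ne j$. This group has no nontrivial finite quotient, so it is trivial if it is virtually polycyclic. That covers the case where one of the two factors has type (A). By Theorem \ref{fibre}, it also covers the case where both have type (E).

Otherwise one of the two factors, say $G_i$, has type (B), (C) or (D). The kernel of $G_j\to Q_{ij}$ is dense, and it is nonabelian because it contains $N_j$. By Lemma \ref{short} and Proposition \ref{normalizer}, it equals $G_j$.

{\bf Step III.} Now $P$ maps onto every pair of factors, and we finish as in \cite{BM}. Given $g_2,\dots,g_n\in G_1$, choose $p_j\in P$ with first coordinate $g_j$ and $j$-th coordinate $1$. Then
\[
[p_2,\dots,p_n]=([g_2,\dots,g_n],1,\dots,1).
\]
The same holds for each factor, so $P$ contains the $(n-1)$-st term of the lower central series of $G$. Finitely generated nilpotent groups are LERF, so $P$ is separable. Since it is dense, $P=G$.
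\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P<G$ be finitely presented, and suppose that $\widehat P\to\widehat G$ is an isomorphism. Choose a standard finite index subgroup of each $G_i$, and let $G'$ be their product. Then $P'=P\cap G'$ is finitely presented. The map $\widehat{P'}\to\widehat{G'}$ is an isomorphism, since it is the restriction of $\widehat P\to\widehat G$ to corresponding open subgroups.

By Lemma \ref{subdirect}, $P'$ is subdirect. By Proposition \ref{dense}, $P'=G'$. So $P$ is a dense subgroup of finite index in $G$, and therefore $P=G$.
\end{proof}

\begin{thebibliography}{BHMS}

\bibitem[Ag1]{Ago2} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011), 1--17.

\bibitem[Ag2]{Ago} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

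\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{$3$-manifold groups}, European Mathematical Society, 2015.

\bibitem[BaR]{BaR} G. Baumslag and J. Roseblade, \emph{Subgroups of direct products of free groups}, J. London Math. Soc. 30 (1984).

\bibitem[BF]{BF} M. Boileau and S. Friedl, \emph{Grothendieck rigidity of $3$-manifold groups}, arXiv:1710.02746.

\bibitem[BG]{BG} M. Bridson and F. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004).

\bibitem[BHMS]{BHMS} M. Bridson, J. Howie, C. Miller and H. Short, \emph{Subgroups of direct products of limit groups}, Ann. of Math. 170 (2009).

\bibitem[BM]{BM} M. Bridson and C. Miller, \emph{Structure and finiteness properties of subdirect products of groups}, Proc. London Math. Soc. 98 (2009).

\bibitem[BR]{BR} M. Bridson and A. Reid, \emph{Relatively hyperbolic groups, Grothendieck pairs, and uncountable profinite ambiguity among fibre products}, arXiv:2507.15009.

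\bibitem[BRS]{BRS} M. Bridson, A. Reid and R. Spitler, \emph{Absolute profinite rigidity, direct products, and finite presentability}, arXiv:2312.06058.

\bibitem[BW]{BW} M. Bridson and H. Wilton, \emph{Subgroup separability in residually free groups}, Math. Z. 260 (2008).

\bibitem[Bro]{Bro} R. Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. 86 (1986).

\bibitem[CL]{CL} M. Casals-Ruiz and J. Lopez de Gamiz Zearra, \emph{Finitely presented subgroups of direct products of graphs of groups with free abelian vertex groups}, arXiv:2310.05795.

\bibitem[CF]{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. 23 (2019).

\bibitem[CS]{CS} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem[DD]{DD} W. Dicks and M. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

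\bibitem[DW]{DW} L. van den Dries and A. Wilkie, \emph{Gromov's theorem on groups of polynomial growth and elementary logic}, J. Algebra 89 (1984).

\bibitem[FH]{FH} M. Feighn and M. Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999).

\bibitem[Flo]{Flo} W. Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. 57 (1980).

\bibitem[Gro]{Gro} A. Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970).

\bibitem[Had]{Had} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020).

\bibitem[KM]{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[Liu]{Liu} Y. Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020).

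\bibitem[LR]{LR} D. Long and A. Reid, \emph{Grothendieck's problem for $3$-manifold groups}, Groups Geom. Dyn. 5 (2011).

\bibitem[PP]{PP} A. Papadopoulos and R. Penner, \emph{A characterization of pseudo-Anosov foliations}, Pacific J. Math. 130 (1987), 359--377.

\bibitem[PT]{PT} V. Platonov and O. Tavgen', \emph{On the Grothendieck problem of profinite completions of groups}, Dokl. Akad. Nauk SSSR 288 (1986).

\bibitem[Sho]{Sho} H. Short, \emph{Finitely presented subgroups of a product of two free groups}, Q. J. Math. 52 (2001).

\bibitem[Sun]{Sun} H. Sun, \emph{All finitely generated $3$-manifold groups are Grothendieck rigid}, arXiv:2103.00547.

\bibitem[Wis]{Wis} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
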